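\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mC}{\mathsf{C}}
\newcommand{\mS}{\mathsf{S}}
\newcommand{\mD}{\mathsf{D}}
\newcommand{\mE}{\mathsf{E}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Endpoint bounds on M\'etivier groups]{Weak-type $(1,1)$ bounds for wave propagators and Bochner--Riesz means on M\'etivier groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sub-Laplacian on a Heisenberg group, or on any M\'etivier group, of topological dimension $d$. We prove that $e^{i\sqrt L}(1+L)^{-(d-1)/4}$ and $(1-L)_+^{(d-1)/2}$ are of weak-type $(1,1)$. The proof for the first operator also supplies the endpoint in the $L^p$ wave estimates of Martini and M\"uller.
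\end{abstract}

\maketitle

\section{Introduction}

Let $G=\R^{2n}\times\R^m$, $n,m\ge1$, be a two-step nilpotent group with product
$$(x,u)(x',u')=(x+x',\,u+u'+\tfrac12[x,x']),$$
and for $\mu\in\R^m$ define the skew-symmetric matrix $J_\mu$ by $\langle J_\mu x,x'\rangle=\mu\cdot[x,x']$. We assume that $G$ is a \emph{M\'etivier group}, which means that $J_\mu$ is invertible for $\mu\neq0$. The Heisenberg groups, and all groups of Heisenberg type, are examples. Let $L=-\sum_{j=1}^{2n}X_j^2$, where $X_j$ is the left-invariant vector field equal to $\partial_{x_j}$ at the origin. We write $d=2n+m$ for the topological dimension of $G$ and $Q=2n+2m$ for the homogeneous dimension.

Our concern is the endpoint behaviour on $L^1$ of the wave propagators and Bochner--Riesz means
$$W_\alpha=e^{i\sqrt L}(1+L)^{-\alpha/2},\qquad S_R^\alpha=(1-L/R^2)_+^\alpha .$$

For the Laplacian on $\R^d$, Miyachi \cite{Mi} and Peral \cite{Pe} showed that $W_\alpha$ is bounded on $L^p$, $1<p<\infty$, when
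\begin{equation}\label{range}
\alpha\ge(d-1)\,|1/p-1/2|.
\end{equation}
Seeger, Sogge and Stein \cite{SSS} extended this to Fourier integral operators, and Tao \cite{T04} proved that such operators are of weak-type $(1,1)$ at the limiting order $-(d-1)/2$. These theorems do not apply on $G$. Already on the Heisenberg group the wave kernel is singular on infinitely many surfaces, which accumulate at the origin \cite{Na}.

Nevertheless \eqref{range} is still the relevant condition. It is necessary \cite{MMN}. With strict inequality it was shown to be sufficient by M\"uller and Stein \cite{MS99} on the Heisenberg group, and by Martini and M\"uller \cite{MM24} on all M\'etivier groups. On groups of Heisenberg type, M\"uller and Seeger \cite{MSe} obtained the case of equality for $1<p<\infty$, together with a Hardy space estimate at $p=1$. To our knowledge the weak-type $(1,1)$ estimate has remained open, even on the three-dimensional Heisenberg group.

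We prove it by showing that the only obstruction to $L^1$ boundedness is a one-dimensional singular integral. For $\gamma\in\R$ put $t_\pm^{-i\gamma}=|t|^{-i\gamma}\one_{\pm t>0}$, and let $P_\pm$ be the Fourier multiplier $(\mu_1)_\pm^{-i\gamma}$, acting in the central variable $u_1$. When $\gamma=0$ these are combinations of the identity and the Hilbert transform.

\begin{theorem}\label{wave}
Let $\alpha=\frac{d-1}2+i\gamma$. There are measures $\nu_0,\nu_+,\nu_-$ on $G$, of total variation at most $C(1+|\gamma|)^C$, such that
\begin{equation}\label{structure}
W_\alpha f=f*\nu_0+P_+(f*\nu_+)+P_-(f*\nu_-)
\end{equation}
for all $f\in L^2(G)$. In particular $W_{(d-1)/2}$ is of weak-type $(1,1)$.
\end{theorem}

The order cannot be lowered, by Marcinkiewicz interpolation and the necessity of \eqref{range}. Complex interpolation gives the case of equality that is missing from \cite{MM24}:

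\begin{corollary}\label{lp}
If $1<p<\infty$ and $\alpha=(d-1)|1/p-1/2|$, then $W_\alpha$ is bounded on $L^p(G)$.
\end{corollary}

For Bochner--Riesz means, the weak-type $(1,1)$ estimate at $\alpha=(d-1)/2$ is due to Christ \cite{C88} on $\R^d$ and to Christ and Sogge \cite{CS} on compact manifolds. There are abstract versions \cite{T96,COSY}, but on $G$ they involve $Q$ rather than $d$, as does the multiplier theorem of Christ \cite{C91} and Mauceri and Meda \cite{MaMe}. M\"uller and Stein \cite{MS94} and Hebisch \cite{He} discovered that $Q$ can be replaced by $d$ in the multiplier theorem; see also \cite{Ma}. Thus a compactly supported multiplier with more than $d/2$ derivatives in $L^2$ is bounded on $L^1(G)$, and the number $d/2$ is optimal \cite{MS94,MM16}. This covers $S^\alpha_R$ for $\alpha>(d-1)/2$. We reach the endpoint, in the largest Besov space of that order.

\begin{theorem}\label{besov}
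If $F$ is an even, compactly supported function in $B^{d/2}_{2,\infty}(\R)$, then $F(\sqrt L)$ is of weak-type $(1,1)$.
\end{theorem}

The Fourier transform of $(1-\lambda^2)_+^\alpha$ is $O(|t|^{-\alpha-1})$, so this function lies in $B^{\alpha+1/2}_{2,\infty}$. By scaling and the density of $L^1\cap L^2$ in $L^1$ we obtain

\begin{corollary}
The operators $S_R^{(d-1)/2}$ are of weak-type $(1,1)$ uniformly in $R$. For every $f\in L^1(G)$ they converge to $f$ in measure as $R\to\infty$.
\end{corollary}

Like M\"uller and Seeger, we write the wave propagator as a superposition of Schr\"odinger propagators and use Mehler's formula. We keep time as a variable, which costs nothing because of the dilation symmetry. The space-time Fourier transform of the kernel is then explicit. After a quadratic change of variables, each piece of it becomes a Euclidean Fourier integral multiplier with uniform bounds, so that no parametrix is needed at the caustics. The treatment of these multipliers adapts Tao's idea \cite{T04} of discarding a degenerate portion and factoring the rest into a singular integral and an average. The form of it proved here allows the singular integral to act in any single prescribed direction. By choosing a central direction we make the conclusion independent of the group law.

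Theorem \ref{besov} is proved by the method of C.~Fefferman \cite{Fe} and Christ \cite{C88}, in which part of the bad function is estimated in $L^2$. We use finite speed of propagation as in \cite{T96} (see also \cite{Se}), and Hebisch's weighted Plancherel estimate. The latter has been combined with localization in the central frequency before, for instance by Niedorf \cite{Ni}. Here the localization is tied to the size of the Calder\'on--Zygmund balls, and it provides the orthogonality between different sizes.

\section{Notation}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Constants may depend on $G$, and on the number of derivatives being estimated. In the proof of Theorem \ref{wave} the parameter $\gamma$ is fixed, and a bound for a quantity involving $\gamma$ may also contain a factor $(1+|\gamma|)^C$. The small constants $c,c_0,\eps$ never depend on $\gamma$.

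Convolution is given by $f*k(g)=\int f(g')k(g'^{-1}g)\,dg'$, and dilation by $t\circ(x,u)=(tx,t^2u)$. Balls in $G$ are taken in the left-invariant Carnot--Carath\'eodory metric. The ball of radius $t$ about the origin has measure $ct^Q$ and lies in a set $\{|x|\lesssim t,\ |u|\lesssim t^2\}$.

The matrix $|J_\mu|=(-J_\mu^2)^{1/2}$ has eigenvalues $\omega_1(\mu),\dots,\omega_n(\mu)$, each repeated twice. By the M\'etivier condition it is a smooth function of $\mu\ne0$, and $\omega_j(\mu)\sim|\mu|$. For $x\neq0$ the map $\mu\mapsto J_\mu x$ embeds $\R^m$ in $x^\perp$, and so
\begin{equation}\label{dim}
m\le 2n-1.
\end{equation}

The Euclidean Fourier transform is $\hat k(\zeta)=\int k(y)e^{-iy\cdot\zeta}\,dy$. The total variation of a measure $\nu$ is $\|\nu\|$, and integrable functions are regarded as measures. If $v$ is a non-zero vector and $k$ is a tempered distribution, we let $\|k\|_{\X(v)}$ be the infimum of $\|\nu_0\|+\|\nu_+\|+\|\nu_-\|$ over all representations
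$$\hat k(\zeta)=\hat\nu_0(\zeta)+(v\cdot\zeta)_+^{-i\gamma}\,\hat\nu_+(\zeta)+(v\cdot\zeta)_-^{-i\gamma}\,\hat\nu_-(\zeta).$$
This norm is countably subadditive. It does not change if $v$ is multiplied by a positive number, or if $k$ and $v$ are pushed forward by an invertible linear map. On $G$ or $G\times\R$ we write $\|k\|_\X$ when $v$ is the unit vector in the $u_1$ direction. The norm $\|k\|_\X$ is also invariant under the shears
\begin{equation}\label{shear}
(x,u)\mapsto(x,u+\tfrac14|x|^2q),\qquad q\in\R^m,
\end{equation}
because these commute with translations in $u$.

\section{Kernels of functions of the sub-Laplacian}

We shall use two general facts. If $F$ is even and $\hat F$ is supported in $[-t,t]$, then the kernel of $F(\sqrt L)$ is supported in the closed ball of radius $t$ \cite{Me}. If instead $F$ is supported in $[1/2,2]$, then by \cite{C91,MaMe}
\begin{equation}\label{crude}
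\|\text{kernel of }F(t\sqrt L)\|_1\lesssim\|F\|_{C^Q}\qquad(t>0).
\end{equation}

For $\re z>0$ let $p_z$ be the kernel of $e^{-zL}$. Mehler's formula \cite{Cy} states that
$$\int p_z(x,u)e^{-i\mu\cdot u}\,du=\prod_{j=1}^n\frac{\omega_j(\mu)}{4\pi\sinh z\omega_j(\mu)}\ \exp\Big(-\frac14\big\langle|J_\mu|\coth(z|J_\mu|)x,x\big\rangle\Big).$$
We need it at the complex times $z(r)=r^{-2}-ir^{-1}$, and after a shear.

\begin{lemma}\label{mehler}
Let $r\ge1$, $w=1+i/r$ and $q,\sigma\in\R^m$. Define the commuting symmetric matrices
$$\mC=\cos(w|J_\sigma|),\qquad \mS=\frac{\sin(w|J_\sigma|)}{|J_\sigma|},\qquad \mD=\mC-(q\cdot\sigma)\mS .$$
Then the Fourier transform of $p_{z(r)}(x,u+\frac14|x|^2q)$ at $(\xi,r\sigma)$ is
$$\Delta\exp\Big(\frac ir\langle\mS\mD^{-1}\xi,\xi\rangle\Big),\qquad
\Delta=\prod_{j=1}^n\Big(\cos w\omega_j(\sigma)-(q\cdot\sigma)\frac{\sin w\omega_j(\sigma)}{\omega_j(\sigma)}\Big)^{-1}.$$
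\end{lemma}

\begin{proof}
Put $\mu=r\sigma$. The shear multiplies the right side of Mehler's formula by $e^{i(q\cdot\mu)|x|^2/4}$. On the plane belonging to the eigenvalue $\omega=\omega_j(\mu)$ we then have the Gaussian $e^{-\kappa|x|^2/4}$, where $\kappa=\omega\coth z\omega-iq\cdot\mu$ has positive real part. Its Fourier transform is $4\pi\kappa^{-1}e^{-|\xi|^2/\kappa}$. Now substitute $z\omega=-iw\omega_j(\sigma)$.
\end{proof}

Note that $\mC$ and $\mS$ are entire in $(w,\sigma)$. Since $\Delta$ is a continuous square root of $1/\det\mD$, bounds for $\mD^{-1}$ and for the derivatives of $\mD$ give bounds for the derivatives of $\Delta$.

The rest of this section is needed only for Theorem \ref{besov}. Let $U=-i\nabla_u$, which commutes with $L$. For a bounded Borel function $H(\lambda,\mu)$ let $k_H$ be the kernel of $H(\sqrt L,U)$. For $l\in\Z_{\ge0}^n$ put $E_l(\mu)=\sum_j(2l_j+1)\omega_j(\mu)$. The Fourier transform of $k_H$ in $u$ is
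$$\sum_lH(\sqrt{E_l(\mu)},\mu)\,\varphi_l^\mu(x),$$
where the $\varphi^\mu_l$ are products of Laguerre functions; see e.g.\ \cite{MM14}. They are orthogonal, with $\|\varphi_l^\mu\|_2^2=\prod_j(\omega_j(\mu)/2\pi)$, and $\varphi_l^\mu$ is an eigenfunction of $\mathcal H_\mu=-\Delta_x+\frac14|J_\mu x|^2$ with eigenvalue $E_l(\mu)$. Hence $\|k_H\|_2^2=\int|H|^2\,d\varpi$, where
$$\int H\,d\varpi=(2\pi)^{-n-m}\int\sum_lH(\sqrt{E_l(\mu)},\mu)\prod_j\omega_j(\mu)\,d\mu .$$

The operator $\mathcal H_\mu$ is a sum of commuting one-dimensional harmonic oscillators with frequencies $\sim|\mu|$. Therefore $\||x|^af\|_2\lesssim|\mu|^{-a}\|\mathcal H_\mu^{a/2}f\|_2$ for each fixed $a\ge0$. This gives the weighted estimate of \cite{He,Ma}:
\begin{equation}\label{weight}
\||x|^ak_H\|_2^2\lesssim\int|H(\lambda,\mu)|^2(\lambda/|\mu|)^{2a}\,d\varpi .
\end{equation}

\begin{lemma}\label{planch}
If $H(\lambda)\ge0$ and $\kappa>0$, then
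$$\int H(\lambda)\one_{|\mu|\le\kappa}\,d\varpi\lesssim\kappa^m\int_0^\infty H(\lambda)\lambda^{2n-1}\,d\lambda .$$
\end{lemma}

\begin{proof}
Write $\mu=t\mu'$ with $|\mu'|=1$, and substitute $\lambda^2=tE_l(\mu')$. Then $t^{n+m-1}dt=2E_l(\mu')^{-n-m}\lambda^{Q-1}d\lambda$, and $t\le\kappa$ becomes $E_l(\mu')\ge\lambda^2/\kappa$. As $E_l(\mu')\sim1+|l|$, the sum of $E_l(\mu')^{-n-m}$ over these $l$ is $O((\kappa/\lambda^2)^m)$.
\end{proof}

\section{Proof of Theorem \ref{wave}. Reduction to a space-time kernel}

We first draw the consequences of \eqref{structure}. On the real line the multipliers $t_\pm^{-i\gamma}$ satisfy Mikhlin's condition. By Fubini's theorem $P_\pm$ are of weak-type $(1,1)$ on $G$, and hence so is $W_\alpha$.

Next let $f^\#$ denote the Fefferman--Stein sharp function in the variable $u_1$ alone. Mikhlin multipliers map $L^\infty$ to $BMO$, so \eqref{structure} gives $\|(W_\alpha f)^\#\|_\infty\lesssim\|f\|_\infty$ for $f\in L^2\cap L^\infty$ and $\re\alpha=\frac{d-1}2$, with polynomial growth in $\gamma$. For $\re\alpha=0$ we have $\|(W_\alpha f)^\#\|_2\lesssim\|f\|_2$. Linearize the sharp function and apply Stein's interpolation theorem, as in \cite{FS}. This yields $\|(W_\alpha f)^\#\|_p\lesssim\|f\|_p$ for $2\le p<\infty$ and $\alpha=(d-1)(\frac12-\frac1p)$. The inequality $\|g\|_p\le C_p\|g^\#\|_p$ of \cite{FS}, valid for $g\in L^2(\R)$, can now be applied on almost every line. This proves Corollary \ref{lp} for $p\ge2$, and duality and complex conjugation give $p<2$.

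It remains to prove \eqref{structure}. Fix $\alpha=\frac{d-1}2+i\gamma$. Since $u_1$ is a central variable, $P_\pm$ commute with convolution. So we must show that the kernel of $W_\alpha$ has $\X$ norm $O(1)$.

Let $\chi$ be a smooth function which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $l=0,\dots,Q$ define a distribution on $G\times\R$ by
$$\K_l(\cdot,t)=\int e^{irt}\chi(r)\,r^{-\alpha-l-1/2}\,p_{z(r)}\,dr .$$
The $p_{z(r)}$ are kernels of contractions on $L^2$, and $\re\alpha+\frac12=\frac d2>1$. Thus the integral converges absolutely against Schwartz functions on $G$.

\begin{proposition}\label{spacetime}
We have $\|\K_l\|_\X\lesssim1$.
\end{proposition}

Let us assume this for now and finish the proof. Fix a non-negative $\phi\in C_0^\infty(1,2)$, not identically zero. Multiply $\K_l$ by $\phi(t)(2t)^{1/2-\alpha-l}$, and push it forward to $G$ by the map
$$(g,t)\mapsto(4t)^{-1/2}\circ g .$$
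This takes finite measures to finite measures. It intertwines $P_\pm$ up to the unimodular factor $(4t)^{i\gamma}$, which can be absorbed in the measures. The result therefore has $\X$ norm $O(1)$. It is the kernel of $F_l(\sqrt L)$, where
$$F_l(\lambda)=\iint\phi(t)(2t)^{1/2-\alpha-l}\chi(r)r^{-\alpha-l-1/2}e^{irt-z(r)\lambda^2/4t}\,dr\,dt .$$

This is a smooth function of $\lambda\ge0$. The substitution $r=\lambda s/2t$ turns it into
$$\lambda^{1/2-\alpha-l}\iint\phi(t)\chi(\lambda s/2t)\,s^{-\alpha-l-1/2}e^{-t/s^2}\,e^{i\lambda(s+s^{-1})/2}\,ds\,dt .$$
For large $\lambda$ the factor $\chi$ can be dropped with a rapidly decreasing error. The remaining amplitude is flat at $s=0$ and is a symbol at infinity. The phase has a single critical point $s=1$, which is non-degenerate. By stationary phase, $e^{-i\lambda}F_l(\lambda)$ is a classical symbol with leading term
$$\lambda^{-\alpha-l}\,(2\pi i)^{1/2}\int\phi(t)e^{-t}\,dt .$$
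The coefficients and remainders in its expansion grow at most polynomially in $\gamma$.

We can therefore choose constants $c_l=O(1)$ successively so that
$$F(\lambda)=e^{i\lambda}(1+\lambda^2)^{-\alpha/2}-\sum_{l=0}^Qc_lF_l(\lambda)$$
and its first $Q$ derivatives are $O((1+\lambda)^{-Q-1})$. By \eqref{crude}, the portion $\lambda\sim2^j$ of $F(\lambda)-F(0)e^{-\lambda^2}$ has a kernel of $L^1$ norm $O(2^{-|j|})$, for each $j\in\Z$. So $F(\sqrt L)$ has a kernel of $L^1$ norm $O(1)$, and Theorem \ref{wave} follows.

\section{Proof of Theorem \ref{wave} continued. Localization and shearing}

We derive Proposition \ref{spacetime} from the following Euclidean statement, whose proof occupies the next two sections.

\begin{proposition}\label{euclid}
For each $N\ge1$ there is an integer $M$ with the following property. Let $\Gamma\ge1$, and let $h$ be a smooth real function on $\R^N$ with $\|h\|_{C^M(|\theta|\le3)}\le\Gamma$. Let $a_0(\theta)$ and $a(\theta,\rho)$ be smooth and supported where $|\theta|\le1$, with $a=0$ for $\rho\le1$. Suppose that
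\begin{equation}\label{symbol}
|\partial_\theta^\beta a_0|\le1,\qquad|\partial_\theta^\beta(\rho\partial_\rho)^j(a-a_0)|\le\rho^{-1}\qquad(|\beta|+j\le M,\ \rho>0).
\end{equation}
Let $k$ be the distribution on $\R^{N+1}$ whose Fourier transform is supported in $\rho\ge1$ and is given there by
$$\hat k(\rho\theta,\rho)=\rho^{-N/2-i\gamma}e^{i\rho h(\theta)}a(\theta,\rho).$$
Then $\|k\|_{\X(v)}\lesssim\Gamma^C$, uniformly in $v\neq0$.
\end{proposition}

Up to a factor $2\pi$, the Fourier transform of $\K_l$ is
\begin{equation}\label{ft}
\chi(r)\,r^{-d/2-l-i\gamma}\,\hat p_{z(r)}(\xi,\mu),
\end{equation}
where $r$ is dual to $t$. This function is polynomially bounded, by Lemma \ref{mehler} and the estimate $|\cos w\omega|^2=\cos^2\omega+\sinh^2(\omega/r)\gtrsim r^{-2}$. So we may decompose it by partitions of unity, with convergence in the sense of distributions.

Put $\sigma=\mu/r$. Let $c_0<1/2$ be a small constant, and write $1=\sum_{\sigma_0}\psi(\sigma-\sigma_0)$. Here $\sigma_0$ runs over a lattice in $\R^m$, and $\psi$ is a bump function supported in the ball of radius $c_0/2$. For each $\sigma_0$ set
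$$K=1+|\sigma_0|,\qquad\rho=r/K,\qquad s=1/\rho ,$$
so that $w=1+is/K$. We claim that the piece of $\K_l$ cut out by $\psi(\sigma-\sigma_0)$ has
\begin{equation}\label{piece}
\X\text{ norm }O(K^{-d/2}).
\end{equation}
This can be summed over $\sigma_0$, since $d/2>m$ by \eqref{dim}. To prove the claim we split the piece once more, using the cutoffs $\chi(c_0\rho)$ and $1-\chi(c_0\rho)$.

\medskip
\emph{High frequencies.} The unsheared Fourier transform is nearly singular when some $\cos\omega_j(\sigma)$ vanishes. A suitable shear removes the difficulty.

\begin{lemma}\label{choice}
Let $c_0$ be sufficiently small. For each $\sigma_0$ there is a $q$ with $|q|\le1$ such that the following holds on the set $|\sigma-\sigma_0|\le c_0$, $0\le s\le c_0$. The matrices $\mC$, $K\mS$, $\mD$, $\mD^{-1}$ and all their derivatives in $(\sigma,s)$ are $O(1)$, and $\re(\mD^{-2})\ge c$.
\end{lemma}

\begin{proof}
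Suppose at first only that $|\sigma-\sigma_0|\le1$ and $0\le s\le1$. The matrix $wJ_\sigma=J_\sigma+isJ_\sigma/K$ has bounded Hermitian part, and its derivatives of positive order are bounded. By Duhamel's formula, $e^{\pm wJ_\sigma}$ and all their derivatives are $O(1)$. This handles $\mC=\cosh(wJ_\sigma)$. If $|\sigma_0|\ge2$ it also handles $K\mS=KJ_\sigma^{-1}\sinh(wJ_\sigma)$, by the M\'etivier condition. If $|\sigma_0|\le2$ we use instead that $\mS$ is entire. The bounds for $\mD$ follow for every $|q|\le1$.

Take $q=\tau\sigma_0/|\sigma_0|$ with $|\tau|\le1$, or $q=0$ if $\sigma_0=0$. At $(\sigma,s)=(\sigma_0,0)$ the matrix $\mD$ is real and symmetric. It is the identity if $\sigma_0=0$, and otherwise its eigenvalues are
$$\cos\omega_j(\sigma_0)-\tau\,\frac{|\sigma_0|}{\omega_j(\sigma_0)}\sin\omega_j(\sigma_0).$$
These are $n$ affine functions of $\tau$, each with a coefficient vector of length $\sim1$. Hence some $\tau$ makes all of them $\gtrsim1$ in absolute value. The assertions about $\mD^{-1}$ and $\mD^{-2}$ then hold at $(\sigma_0,0)$. By the derivative bounds they persist on a neighbourhood of uniform size.
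\end{proof}

Apply the shear \eqref{shear} with this $q$. It commutes with our cutoffs, which depend only on $(\mu,r)$, and it preserves the $\X$ norm. Put $\eta=\xi/r$ and $\Theta(\sigma,s)=K\mS\mD^{-1}$. Since $\chi(r)=1$ where $\chi(c_0\rho)\ne0$, Lemma \ref{mehler} shows that the high frequency portion of \eqref{ft} becomes
$$(K\rho)^{-d/2-l-i\gamma}\,\psi(\sigma-\sigma_0)\chi(c_0\rho)\,\Delta\,e^{i\rho\langle\Theta(\sigma,s)\eta,\eta\rangle}.$$
From $\partial_w\mS=\mC$ and $\partial_w\mC=-|J_\sigma|^2\mS$ we find $\partial_w(\mS\mD^{-1})=\mD^{-2}$, so that $\partial_s\Theta=i\mD^{-2}$. The last display is thus equal to
$$K^{-d/2-l-i\gamma}\,\rho^{-d/2-i\gamma}e^{i\rho h}\,a,$$
where $h=\langle\Theta(\sigma,0)\eta,\eta\rangle$ is real and
$$a=s^l\,\psi(\sigma-\sigma_0)\chi(c_0/s)\,\Delta\,\exp\Big(-\int_0^1\langle\mD(\sigma,\tau s)^{-2}\eta,\eta\rangle\,d\tau\Big).$$

By Lemma \ref{choice}, $a$ is a smooth function of $(\sigma,\eta,s)$ up to $s=0$, and each of its der{i}vatives is $O(e^{-c|\eta|^2})$. Each derivative of $h$ is $O(1+|\eta|^2)$. We extend $h$ to all $\sigma$ by multiplying it by a cutoff equal to $1$ on the support of $a$.

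Finally, decompose $a$ by a partition of unity in $\eta$ into pieces supported in balls $|\eta-\eta_0|\le1/2$, with $\eta_0$ in a lattice. On such a piece use the linear coordinates
$$\zeta=K^{-1}(\mu-r\sigma_0,\ \xi-r\eta_0,\ r)=(\rho\theta,\rho),\qquad\theta=(\sigma-\sigma_0,\eta-\eta_0).$$
In these coordinates $\mu_1=v\cdot\zeta$ for some $v\neq0$. Proposition \ref{euclid} applies with $N=d$ and $\Gamma\sim1+|\eta_0|^2$. Here $a_0$ is the value of the amplitude at $s=0$, and \eqref{symbol} holds after division by $Ce^{-c|\eta_0|^2}$. Summing in $\eta_0$ gives \eqref{piece} for the high frequencies.

\medskip
\emph{Low frequencies.} Here $r\ge1$ and $s\ge c_0/2$, and we take $q=0$. There are finitely many $\sigma_0$ with $|\sigma_0|\le2$. For these, $(\mu,r)$ lies in a compact set, and we have a Schwartz function of $(\xi,\mu,r)$. This is acceptable.

Suppose then that $|\sigma_0|>2$, and put
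$$\mE=e^{2iw|J_\sigma|}=\exp\big(2i|J_\sigma|-2s|J_\sigma|/K\big).$$
This is a normal matrix of norm at most $e^{-cs}$. Lemma \ref{mehler} can be rewritten as
$$\hat p_{z(r)}(\xi,\mu)=\frac{2^ne^{\frac i2w\tr|J_\sigma|}}{\det(1+\mE)^{1/2}}\exp\Big(-\frac1r\big\langle|J_\sigma|^{-1}(1-\mE)(1+\mE)^{-1}\xi,\xi\big\rangle\Big).$$
The derivatives of $|J_\sigma|$ of positive order are bounded. So, by Duhamel's formula, the derivatives of $\mE$ and of $e^{\frac i2w\tr|J_\sigma|}$ with respect to $\partial_\sigma$ and $s\partial_s$ are $O(e^{-cs})$. The matrix $K|J_\sigma|^{-1}(1-\mE)(1+\mE)^{-1}$ has bounded derivatives of the same kind, and its real part is $\ge c$.

Localize smoothly to $s\sim s_0$, where $s_0\gtrsim1$ is dyadic, and let $r_0=K/s_0$. In the linear coordinates
$$\big(\xi/\sqrt{Kr_0},\ (\mu-r\sigma_0)/r_0,\ r/r_0\big)$$
we obtain a function whose Schwartz seminorms are $O(r_0^{-d/2}e^{-cs_0})$. Its inverse Fourier transform has $L^1$ norm $O(K^{-d/2}s_0^{d/2}e^{-cs_0})$. Summing in $s_0$ completes the proof of \eqref{piece}, and hence that of Proposition \ref{spacetime}.

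\section{Proof of Theorem \ref{wave} continued. The main term}

We are left with Proposition \ref{euclid}. Replacing $\rho$ by $\rho/\Gamma$ replaces $h$ by $h/\Gamma$, and costs a factor $\Gamma^{N/2}$ in the multiplier and a factor $\Gamma$ in \eqref{symbol}. So we may assume that $\Gamma=1$, and also that $|v|=1$. Ignoring a power of $2\pi$, we have
$$k(y,\tau)=\int_0^\infty\!\!\int e^{i\rho(\tau+y\cdot\theta+h(\theta))}\rho^{N/2-i\gamma}a(\theta,\rho)\,d\theta\,d\rho .$$
Choose $\beta\in C_0^\infty(1/2,2)$ with $\sum_R\beta(\rho/R)=1$ for $\rho>0$, where $R$ runs over the powers of $2$. Then $k=\sum_{R\ge1}k_R$, where $k_R$ is obtained by inserting $\beta(\rho/R)$ in the integral.

Stationary phase suggests that $k$ is concentrated on the hypersurface
$$Z(\theta)=\big(-\nabla h(\theta),\ \theta\cdot\nabla h(\theta)-h(\theta)\big),$$
which has normal $(\theta,1)$, and that its profile across the hypersurface is always the same. The idea is to lay this profile along lines parallel to $v$. For a real symmetric matrix $A$ let
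$$c_A=(2\pi)^{N/2}|\det A|^{1/2}e^{i\pi\sgn A/4},$$
where $\sgn A$ is the signature. Define
$$g(\theta)=c_{h''(\theta)}\,a_0(\theta),\qquad V(\theta)=\frac v{v\cdot(\theta,1)},\qquad\Omega(t)=\int e^{ist}s^{-i\gamma}\beta(s)\,ds .$$
The vector $V(\theta)$ is defined for almost every $\theta$. Let $m_R$ be the measure given by
$$\int f\,dm_R=R^{-i\gamma}\iint f\big(Z(\theta)+tV(\theta)/R\big)\,\Omega(t)g(\theta)\,dt\,d\theta .$$

We compute that
$$\hat m_R(\zeta)=2\pi\int e^{-iZ(\theta)\cdot\zeta}\,(V(\theta)\cdot\zeta)_+^{-i\gamma}\,\beta(V(\theta)\cdot\zeta/R)\,g(\theta)\,d\theta .$$
For $\rho>0$ we have $\sum_{R\ge1}\beta(\rho/R)=1-\beta_0(\rho)$ with $\beta_0\in C_0^\infty(\R)$. Hence
$$\sum_{R\ge1}\hat m_R(\zeta)=(v\cdot\zeta)_+^{-i\gamma}\hat\nu_+(\zeta)+(v\cdot\zeta)_-^{-i\gamma}\hat\nu_-(\zeta),$$
where
$$\hat\nu_\pm(\zeta)=2\pi\int_{\pm v\cdot(\theta,1)>0}e^{-iZ(\theta)\cdot\zeta}\,|v\cdot(\theta,1)|^{i\gamma}\,\big(1-\beta_0(V(\theta)\cdot\zeta)\big)\,g(\theta)\,d\theta .$$
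For fixed $\theta$ the integrand is the Fourier transform of a measure on a line. Its total variation is $O(|g(\theta)|)$, however long $V(\theta)$ may be. So $\|\nu_\pm\|\lesssim1$, and it suffices to prove that
\begin{equation}\label{error}
\|k_R-m_R\|\lesssim R^{-c}.
\end{equation}
For bounded $R$ this is trivial, so we take $R$ large.

\section{Proof of Theorem \ref{wave} continued. The degenerate and non-degenerate packets}

We use a decomposition slightly coarser than that of \cite{SSS}. Let $\eps>0$ be small, and put
$$\delta=R^{-1/2+\eps},\qquad\Lambda=R\delta^2=R^{2\eps}.$$
The errors of size $\delta\Lambda^C$ met below have $C$ independent of $\eps$. We choose $\eps$ so that they are all at most $\Lambda^{-2}$.

Fix a radial $\phi\in C_0^\infty$ of integral one, supported in the unit ball of $\R^N$. Insert the factor $\delta^{-N}\phi((\theta-\theta_0)/\delta)$ in the definitions of $k_R$ and $m_R$, and call the results $k_{R,\theta_0}$ and $m_{R,\theta_0}$. We recover $k_R$ and $m_R$ by integrating over $|\theta_0|\le2$.

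Fix $\theta_0$, and write $A=h''(\theta_0)$, $\theta=\theta_0+\delta\vartheta$ and $\rho=Rs$. The function
$$h_0(\vartheta)=\delta^{-2}\big(h(\theta)-h(\theta_0)-\delta\vartheta\cdot\nabla h(\theta_0)\big)$$
differs from $\frac12\langle A\vartheta,\vartheta\rangle$ by $O(\delta)$ in $C^{M-3}(|\vartheta|\le1)$. We push both measures forward to the coordinates
$$Y=R\delta\,(y+\nabla h(\theta_0)),\qquad T=R\,(\tau+y\cdot\theta_0+h(\theta_0)),$$
and drop their common factor $R^{-i\gamma}$. Then $k_{R,\theta_0}$ has density
$$\Lambda^{-N/2}\iint e^{is(T+Y\cdot\vartheta+\Lambda h_0(\vartheta))}s^{N/2-i\gamma}\beta(s)\,a(\theta,Rs)\,\phi(\vartheta)\,d\vartheta\,ds .$$

This is the inverse Fourier transform of a compactly supported function of $(s\vartheta,s)$. Replace $h_0$ by its quadratic part and $a(\theta,Rs)$ by $a_0(\theta_0)$. That function changes by $O(\delta\Lambda^C)$ in $C^{N+2}$. Therefore
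\begin{equation}\label{freeze}
\|k_{R,\theta_0}-a_0(\theta_0)\Phi_A\|\lesssim\Lambda^{-1},
\end{equation}
where
$$\Phi_A(Y,T)=\Lambda^{-N/2}\iint e^{is(T+Y\cdot\vartheta+\frac\Lambda2\langle A\vartheta,\vartheta\rangle)}s^{N/2-i\gamma}\beta(s)\phi(\vartheta)\,d\vartheta\,ds .$$

\begin{lemma}\label{quadratic}
Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $A$. Then
\begin{equation}\label{size}
\|\Phi_A\|_1\lesssim\prod_{j=1}^N(|\lambda_j|+\Lambda^{-1})^{1/2}.
\end{equation}
If $|\lambda_j|\ge\Lambda^{-1/2}$ for all $j$, then $\Phi_A$ is within $O(\Lambda^{-1/2})$ in $L^1$ of the push-forward of $c_A\phi(\vartheta)\Omega(t)\,d\vartheta\,dt$ under the map
$$\Psi_A(\vartheta,t)=\big(-\Lambda A\vartheta,\ t+\tfrac\Lambda2\langle A\vartheta,\vartheta\rangle\big).$$
\end{lemma}

\begin{proof}
We may take $A$ diagonal. Write $\vartheta=(\vartheta',\vartheta'')$, where the $N'$ coordinates in $\vartheta'$ are those with $\Lambda|\lambda_j|\ge1$, and split $Y$ and $A$ accordingly. Substitute
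$$Y'=-\Lambda A'\vartheta_*,\qquad T=t+\tfrac\Lambda2\langle A'\vartheta_*,\vartheta_*\rangle ,$$
which has Jacobian $\Lambda^{N'}|\det A'|$. The phase becomes $s$ times
$$t+\tfrac\Lambda2\langle A'(\vartheta'-\vartheta_*),\vartheta'-\vartheta_*\rangle+Y''\cdot\vartheta''+\tfrac\Lambda2\langle A''\vartheta'',\vartheta''\rangle .$$
By Fresnel's formula, integrating the second of these terms against $\phi$ in $\vartheta'$ gives
$$\Big(\frac{2\pi}{s\Lambda}\Big)^{N'/2}|\det A'|^{-1/2}e^{i\pi\sgn A'/4}\,\Big[\exp\Big(\frac i{2s\Lambda}\langle A'^{-1}\nabla',\nabla'\rangle\Big)\phi\Big](\vartheta_*,\vartheta'').$$
The matrices $A'^{-1}/\Lambda$ and $\Lambda A''$ have norm at most $1$. So the expression in square brackets is a Schwartz function, smooth in $s$, with uniform bounds, and the last term of the phase can be absorbed into it. The integrals in $\vartheta''$ and $s$ then produce a Schwartz function of $(\vartheta_*,Y'',t)$. Collecting the factors we obtain $\|\Phi_A\|_1\lesssim\Lambda^{(N'-N)/2}|\det A'|^{1/2}$, which is \eqref{size}.

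Under the further hypothesis we have $N'=N$ and $\|A^{-1}\|/\Lambda\le\Lambda^{-1/2}$. The expression in square brackets is then $\phi(\vartheta_*)+O(\Lambda^{-1/2})$ in the Schwartz topology, and likewise for its $s$-derivatives. The main term contributes exactly $c_A\phi(\vartheta_*)\Omega(t)\,d\vartheta_*\,dt$.
\end{proof}

To prove \eqref{error} we distinguish three kinds of $\theta_0$. In all cases \eqref{freeze} and \eqref{size} give $\|k_{R,\theta_0}\|\lesssim1$, and clearly
$$\|m_{R,\theta_0}\|\lesssim\sup_{|\theta-\theta_0|\le\delta}|\det h''(\theta)|^{1/2}\lesssim1.$$

Suppose first that $|v\cdot(\theta_0,1)|<\Lambda^{-1}$. As $v$ is a unit vector, these $\theta_0$ form a subset of $\{|\theta_0|\le2\}$ of measure $O(\Lambda^{-1})$. Their contribution is acceptable.

Suppose next that some $|\lambda_j|<\Lambda^{-1/2}$. Then \eqref{freeze}, \eqref{size} and the last display show that both measures have total variation $O(\Lambda^{-1/4})$. This too is acceptable.

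In the remaining case we compare the two measures. Write $V=(V',V'')\in\R^N\times\R$, so that $V'\cdot\theta+V''=1$. In the coordinates $(Y,T)$, the measure $m_{R,\theta_0}$ is the push-forward of $g(\theta)\phi(\vartheta)\Omega(t)\,d\vartheta\,dt$ under
$$\Psi(\vartheta,t)=\Big(-\Lambda\nabla h_0+\delta tV'(\theta),\ \ t+\Lambda(\vartheta\cdot\nabla h_0-h_0)-\delta t\,V'(\theta)\cdot\vartheta\Big).$$
For $|\vartheta|\le1$ the matrix $h''(\theta)$ has the same signature as $A$, and $g(\theta)=c_Aa_0(\theta_0)+O(\delta\Lambda^C)$. We may also truncate $\Omega$ smoothly to $|t|\le\Lambda$, at a cost of $O(\Lambda^{-1})$.

On the convex set $\mathcal U=\{|\vartheta|\le1,\ |t|\le\Lambda\}$, the vector $V(\theta)$ and its first derivatives in $\vartheta$ are $O(\Lambda)$. Hence $\Psi=\Psi_A+O(\delta\Lambda^C)$ in $C^1(\mathcal U)$. The inverse of $\Psi_A$ is a quadratic polynomial with coefficients $O(1)$, so
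$$\Psi_A^{-1}\circ\Psi=\mathrm{id}+O(\delta\Lambda^C)\qquad\text{in }C^1(\mathcal U).$$
Such a map is injective. By the change of variables formula, it moves a density with bounded $C^1$ norm and support in $\mathcal U$ by $O(\delta\Lambda^C)$ in $L^1$.

Thus $m_{R,\theta_0}$ is within $O(\Lambda^{-1})$ of the push-forward of $a_0(\theta_0)c_A\phi(\vartheta)\Omega(t)\,d\vartheta\,dt$ under $\Psi_A$. By \eqref{freeze} and Lemma \ref{quadratic} we conclude that $\|k_{R,\theta_0}-m_{R,\theta_0}\|\lesssim\Lambda^{-1/2}$.

Integrating in $\theta_0$ we obtain \eqref{error} with $c=\eps/2$. Proposition \ref{euclid} is proved, and with it Theorem \ref{wave}.

\section{Proof of Theorem \ref{besov}. The Calder\'on--Zygmund decomposition}

From now on constants may depend on $F$. Take a Littlewood--Paley decomposition $F=\sum_{j\ge0}F_j$ into even functions, with $\hat F_j$ supported in $[-2^{j+1},2^{j+1}]$. The hypothesis is that $\|F_j\|_2\lesssim2^{-jd/2}$. Since $d>1$, the series converges uniformly. Away from the support of $F$ the function $F_j$ is $O((2^j|\lambda|)^{-M})$ for every $M$, so we also have
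\begin{equation}\label{fj}
\int|F_j(\lambda)|^2(1+|\lambda|)^{4n}\,d\lambda\lesssim2^{-jd}.
\end{equation}

It is enough to show that $|\{|F(\sqrt L)f|>1\}|\lesssim\|f\|_1$ for $f\in L^1\cap L^2$. The Calder\'on--Zygmund decomposition gives
$$f=f_0+\sum_Bf\one_{E_B}.$$
Here $|f_0|\lesssim\min(1,|f|)$, the balls $B$ have bounded overlap, $\sum|B|\lesssim\|f\|_1$, and the $E_B\subset B$ are disjoint sets with $\int_{E_B}|f|\lesssim|B|$. We shall not need any cancellation. The function $f_0$ is handled by $L^2$ boundedness.

For $i\ge1$ let $b_i$ be the sum of the $f\one_{E_B}$ for which $B$ has radius in $(2^{i-1},2^i]$. Let $b_0$ be the sum over the balls of radius at most $1$. Then $\sum_i\|b_i\|_1\le\|f\|_1$, and by bounded overlap
\begin{equation}\label{density}
\int_{B'}|b_i|\lesssim2^{iQ}\qquad\text{for every ball $B'$ of radius $O(2^i)$.}
\end{equation}

Choose a Schwartz function $\phi$ on $\R^m$ with $\phi(\mu)=1+O(|\mu|^n)$ and with $\hat\phi$ supported in the unit ball. We split
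$$F(\sqrt L)b_i=\sum_{j<i}F_j(\sqrt L)b_i+\sum_{j\ge i}F_j(\sqrt L)(1-\phi(2^iU))b_i+\sum_{j\ge i}F_j(\sqrt L)\phi(2^iU)b_i .$$
The first sum is empty for $i=0$. Otherwise it is supported in $\bigcup_BCB$, by finite speed of propagation, and this set has measure $O(\|f\|_1)$. By Chebyshev's inequality it remains to prove that
\begin{equation}\label{l1}
\sum_i\sum_{j\ge i}\|F_j(\sqrt L)(1-\phi(2^iU))b_i\|_1\lesssim\|f\|_1
\end{equation}
and
\begin{equation}\label{l2}
\Big\|\sum_i\sum_{j\ge i}F_j(\sqrt L)\phi(2^iU)b_i\Big\|_2^2\lesssim\|f\|_1 .
\end{equation}

\section{Proof of Theorem \ref{besov} continued. Large central frequencies}

Let $j\ge i\ge0$, and let $k$ be the kernel of $F_j(\sqrt L)(1-\phi(2^iU))$. The operator $\phi(2^iU)$ is a convolution in $u$ over distances at most $2^i\le4^j$. So $k$ is supported where $|x|\lesssim2^j$ and $|u|\lesssim4^j$.

Put $2a=m+\frac12$, so that $a<n$ by \eqref{dim}. By the choice of $\phi$,
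$$|1-\phi(2^i\mu)|^2|\mu|^{-2a}\lesssim\min(2^{2ai},|\mu|^{-2a})\lesssim\sum_{\kappa\ge2^{-i}}\kappa^{-2a}\one_{|\mu|\le\kappa},$$
where $\kappa$ runs over powers of $2$. From \eqref{weight}, Lemma \ref{planch} and \eqref{fj} we obtain
$$\||x|^ak\|_2^2\lesssim2^{-jd}\sum_{\kappa\ge2^{-i}}\kappa^{m-2a}\lesssim2^{-jd}2^{i/2}.$$
As $a<n$, the integral of $|x|^{-2a}$ over the support of $k$ is $O(2^{j(Q-2a)})=O(2^{j(d-1/2)})$. By Cauchy--Schwarz, $\|k\|_1\lesssim2^{-(j-i)/4}$. Young's inequality now gives \eqref{l1}.

\section{Proof of Theorem \ref{besov} continued. Small central frequencies}

For \eqref{l2} we use the following local estimate.

\begin{lemma}\label{local}
If $j\ge i\ge0$ and $\kappa\ge4^{-i}$, then
$$\|F_j(\sqrt L)\one_{|U|\le\kappa}\,b_i\|_2^2\lesssim2^{-(j-i)(d-1)}(2^i\kappa)^m\|b_i\|_1 .$$
\end{lemma}

\begin{proof}
We majorize the square of the multiplier by one whose kernel lives at scale $2^i$. Let $\psi$ be an even function on $\R$ with $\psi(\lambda)\sim(1+|\lambda|)^{-2n-2}$ and with $\hat\psi$ supported in $[-1,1]$. (Convolve the function on the right with a suitable non-negative Schwartz function.) The function $F_j$ is reproduced by convolution with a Schwartz bump at scale $2^{-j}$. By Cauchy--Schwarz, and because $j\ge i$,
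$$|F_j|^2\lesssim H:=2^j\,|F_j|^2*\psi(2^i\,\cdot).$$
The function $H$ is even, $\hat H$ is supported in $[-2^i,2^i]$, and by \eqref{fj}
$$\int_0^\infty H(\lambda)\lambda^{2n-1}\,d\lambda\lesssim2^{j-i}2^{-jd}.$$

Let $\Psi\ge0$ be a Schwartz function on $\R^m$ with $\Psi\ge1$ on the unit ball and with $\hat\Psi$ compactly supported. Let $k$ be the kernel of $H(\sqrt L)\Psi(U/\kappa)$. Since $1/\kappa\le4^i$, it is supported in a ball of radius $O(2^i)$ about the origin. It is the convolution square of the kernel of the square root of this operator. So by Lemma \ref{planch},
$$\|k\|_\infty\le\int H(\lambda)\Psi(\mu/\kappa)\,d\varpi\lesssim\kappa^m2^{j-i}2^{-jd}.$$
By the spectral theorem and \eqref{density}, the quantity to be estimated is at most a constant times
$$\langle b_i*k,b_i\rangle\lesssim\|k\|_\infty\,2^{iQ}\,\|b_i\|_1 .$$
The lemma follows because $Q=d+m$.
\end{proof}

Let $g_i=\sum_{j\ge i}F_j(\sqrt L)\phi(2^iU)b_i$. For $l\in\Z$ let $\Pi_l$ be the spectral projection to $2^{-l-1}<|U|\le2^{-l}$. We apply Lemma \ref{local} with $\kappa=2^{-l}$ and sum in $j$, using the rapid decay of $\phi$ when $l<i$. This gives
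$$\|\Pi_lg_i\|_2\lesssim2^{-|l-i|/2}\|b_i\|_1^{1/2}\qquad(l<2i).$$
With $\kappa=4^{-i}$ the lemma gives
$$\Big\|\sum_{l\ge2i}\Pi_lg_i\Big\|_2\lesssim2^{-i/2}\|b_i\|_1^{1/2}.$$
The terms of the second kind contribute $O(\|f\|_1)$ to \eqref{l2}, by the triangle inequality. For those of the first kind, the orthogonality of the $\Pi_l$ yields
$$\Big\|\sum_i\sum_{l<2i}\Pi_lg_i\Big\|_2^2\lesssim\sum_l\Big(\sum_i2^{-|l-i|/2}\|b_i\|_1^{1/2}\Big)^2\lesssim\sum_i\|b_i\|_1\le\|f\|_1 .$$
This establishes \eqref{l2}, and Theorem \ref{besov} is proved. \qed

\begin{thebibliography}{99}

\bibitem{COSY} P. Chen, E. M. Ouhabaz, A. Sikora, L. Yan, \emph{Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner--Riesz means}, J. Anal. Math. 129 (2016), 219--283.

\bibitem{C88} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988), 19--42.

\bibitem{C91} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991), 73--81.

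\bibitem{CS} M. Christ, C. D. Sogge, \emph{The weak type $L^1$ convergence of eigenfunction expansions for pseudodifferential operators}, Invent. Math. 94 (1988), 421--453.

\bibitem{Cy} J. Cygan, \emph{Heat kernels for class 2 nilpotent groups}, Studia Math. 64 (1979), 227--238.

\bibitem{Fe} C. Fefferman, \emph{Inequalities for strongly singular convolution operators}, Acta Math. 124 (1970), 9--36.

\bibitem{FS} C. Fefferman, E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. 129 (1972), 137--193.

\bibitem{He} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. 65 (1993), 231--239.

\bibitem{Ma} A. Martini, \emph{Analysis of joint spectral multipliers on Lie groups of polynomial growth}, Ann. Inst. Fourier 62 (2012), 1215--1263.

\bibitem{MM14} A. Martini, D. M\"uller, \emph{Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups}, Proc. London Math. Soc. 109 (2014), 1229--1263.

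\bibitem{MM16} A. Martini, D. M\"uller, \emph{Spectral multipliers on 2-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. 26 (2016), 680--702.

\bibitem{MM24} A. Martini, D. M\"uller, \emph{An FIO-based approach to $L^p$-bounds for the wave equation on 2-step Carnot groups: the case of M\'etivier groups}, arXiv preprint, 2024.

\bibitem{MMN} A. Martini, D. M\"uller, S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023), 785--843.

\bibitem{MaMe} G. Mauceri, S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoamericana 6 (1990), 141--154.

\bibitem{Me} R. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, in Hyperbolic equations and related topics, Academic Press, 1986, 181--192.

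\bibitem{Mi} A. Miyachi, \emph{On some estimates for the wave equation in $L^p$ and $H^p$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980), 331--354.

\bibitem{MSe} D. M\"uller, A. Seeger, \emph{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE 8 (2015), 1051--1100.

\bibitem{MS94} D. M\"uller, E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. 73 (1994), 413--440.

\bibitem{MS99} D. M\"uller, E. M. Stein, \emph{$L^p$-estimates for the wave equation on the Heisenberg group}, Rev. Mat. Iberoamericana 15 (1999), 297--334.

\bibitem{Na} A. Nachman, \emph{The wave equation on the Heisenberg group}, Comm. Partial Differential Equations 7 (1982), 675--714.

\bibitem{Ni} L. Niedorf, \emph{An $L^p$-spectral multiplier theorem with sharp $p$-specific regularity bound on Heisenberg type groups}, J. Fourier Anal. Appl. 30 (2024).

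\bibitem{Pe} J. Peral, \emph{$L^p$ estimates for the wave equation}, J. Funct. Anal. 36 (1980), 114--145.

\bibitem{Se} A. Seeger, \emph{Endpoint estimates for multiplier transformations on compact manifolds}, Indiana Univ. Math. J. 40 (1991), 471--533.

\bibitem{SSS} A. Seeger, C. D. Sogge, E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. 134 (1991), 231--251.

\bibitem{T96} T. Tao, \emph{Weak-type endpoint bounds for Riesz means}, Proc. Amer. Math. Soc. 124 (1996), 2797--2805.

\bibitem{T04} T. Tao, \emph{The weak-type $(1,1)$ of Fourier integral operators of order $-(n-1)/2$}, J. Aust. Math. Soc. 76 (2004), 1--21.

\end{thebibliography}

\end{document}
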